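\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\pt}{\mathbin{\widehat{\otimes}}}
\newcommand{\dg}{\operatorname{dg}}
\newcommand{\db}{\operatorname{db}}
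\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Products of extensions and the global dimension of $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the global dimension and the bidimension, in the sense of Helemskii, of every separable $C^*$-algebra. They coincide and are equal to $0$, $2$ or $\infty$. They are finite exactly when the algebra has a finite chain of ideals whose subquotients are $c_0$-sums of matrix algebras. In particular, $C[0,1]$ and the algebra of compact operators have infinite global dimension.

Without separability, we prove that such a chain is still necessary for finiteness, and that every infinite-dimensional $C^*$-algebra has global dimension at least two. We also show that every uniform algebra other than $C(K)$, for instance the disc algebra, has infinite global dimension.

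The non-zero higher extensions are products of first extensions, given by commutators with operators of finite rank. We use Ramsey's theorem to show that these products have no trivialization.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The \emph{homological dimensions of a Banach algebra} $A$ go back to the work of Helemskii around 1970, see \cite{H2}. They are defined in the exact category of Banach modules, whose conflations are the short exact sequences that split as sequences of Banach spaces. The \emph{global dimension} $\dg A$ is the supremum of the projective dimensions of left modules. The \emph{bidimension} $\db A$ is the supremum of the degrees in which the continuous Hochschild cohomology of $A$ is non-zero for some Banach bimodule. One always has $\dg A\le\db A$.

Helemskii's \emph{global dimension theorem} \cite{H1} states that $\dg A\ge2$ for every commutative Banach algebra with infinite spectrum. The same estimate was obtained by Lykova \cite{Ly} for infinite-dimensional liminal $C^*$-algebras, and by Aristov \cite{Ar} for several classes of separable $C^*$-algebras, including the non-unital ones. The value $2$ is attained by $c_0$ and by other infinite $c_0$-sums of matrix algebras \cite{H2,J}. Tabaldyev \cite{T} proved that it is also attained by $C(K)$ if $K$ is an infinite compact metrizable space with an empty derived set of finite order. Larger values of $\dg C(K)$ were found by Moran \cite{Mo} and Krichevets \cite{Kr}, for non-metrizable spaces $K$.

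Two old problems of the subject, for which we refer to \cite{H2,H3}, have to our knowledge remained open. The first is to find the dimensions of the classical algebras, such as $C[0,1]$, the disc algebra and the algebras of compact or bounded operators on a Hilbert space. For $C[0,1]$, the disc algebra and the compact operators, we know of no earlier lower bound greater than $2$. The second is to decide whether the global dimension theorem holds for all infinite-dimensional $C^*$-algebras. This article solves both.

Our construction can be phrased in terms of the treatment of higher extensions by Gorsky, Nakaoka and Palu \cite{GNP}, which extends that of Yoneda. They define $\Ebb^n$ as the $n$-th tensor power of the bimodule $\Ebb$ of first extensions. Thus a higher extension is a product of first extensions through intermediate objects, and they prove that such a product is zero exactly when it has a \emph{trivialization}. In their terminology, $\dg A$ is a positive global dimension. Our intermediate objects are so small that a trivialization would have to satisfy incompatible estimates.

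In Section~\ref{S_Comm} we attach to a representation of $A$ on a Hilbert space a sequence of first extensions $\vt_1,\vt_2,\dots$, defined by commutators with operators of finite rank. Their products resemble the cocycles of Connes's quantized calculus \cite{Co}. We then determine what a trivialization of such a product must look like. One step uses a variant of Rosenthal's lemma, which plays the part of Phillips's lemma in Helemskii's proof.

In Section~\ref{S_Nonvan} we give a condition under which all these products are non-zero (Theorem~\ref{ThmAll}). We antisymmetrize a trivialization along a quasicentral approximate unit and average it over elements acting as unitaries. In the resulting identity, the first term is small because of a trace estimate, and the last term is small because of quasicentrality. Ramsey's theorem makes the remaining terms small simultaneously, although the total is close to $1$. A shorter argument treats products of length two over any infinite-dimensional $C^*$-algebra (Theorem~\ref{ThmTwo}).

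Sections~\ref{S_Cstar} and \ref{S_Unif} contain the applications. Call a finite chain of closed ideals from $0$ to $A$ a \emph{matricial series} if its subquotients are $c_0$-sums of full matrix algebras. Theorems~\ref{ThmMain} and \ref{ThmUnif} give the following.
\begin{itemize}
\item Every infinite-dimensional $C^*$-algebra satisfies $\dg A\ge2$.
\item Every $C^*$-algebra without a matricial series satisfies $\dg A=\db A=\infty$.
\item Every infinite-dimensional separable $C^*$-algebra with a matricial series satisfies $\dg A=\db A=2$.
\item A uniform algebra on $K$ of finite global dimension is equal to $C(K)$, and some derived set of $K$ of finite order is empty.
\end{itemize}
The upper bound in the third statement uses only standard methods, and its commutative case is Tabaldyev's theorem. The main contribution is in the lower bounds. We do not determine the exact dimensions of non-separable $C^*$-algebras which have a matricial series.

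\subsection{Notation}
Scalars are complex. Unless stated otherwise, Banach algebras have a unit of norm one and modules are unital. The dimensions of a non-unital algebra are those of its unitization. We write $\pt$ for the projective tensor product and $\|\cdot\|_1$ for the trace norm. The expectation of a random variable is denoted by $\Av$.

Throughout, $\pi\colon A\to B(H)$ is a unital contractive representation on a non-zero Hilbert space. We write $a$ for $\pi(a)$ in formulas involving operators. If $A$ is a $C^*$-algebra, then $\pi$ is its universal representation, so that every state has the form $\omega_v=\langle\pi(-)v,v\rangle$ for a unit vector $v$.

\section{Preliminaries}

\subsection{Extensions of Banach modules}

The exact category of Banach left $A$-modules has enough projectives, namely the retracts of the modules $A\pt E$ for Banach spaces $E$. Hence the groups $\Ebb^n(X,Y)$ of \cite[Section~3]{GNP} can be computed by projective resolutions, and they are the groups $\mathrm{Ext}^n_A(X,Y)$ of \cite{H2}. To meet the smallness assumption of \cite{GNP}, one may restrict to modules of cardinality less than a large strong limit cardinal. This does not change the groups.

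By the bar resolution, $\Ebb^n(X,Y)$ is the $n$-th cohomology of the complex of bounded multilinear maps $A^n\times X\to Y$. The differential of a cochain $\phi$ of degree $n-1$ is
\begin{equation}\label{EqDiff}
\begin{split}
(d\phi)(a_1,\dots,a_n;x)={}&a_1\phi(a_2,\dots,a_n;x)
+\sum_{i=1}^{n-1}(-1)^i\phi(\dots,a_ia_{i+1},\dots;x)\\
&+(-1)^n\phi(a_1,\dots,a_{n-1};a_nx).
\end{split}
\end{equation}
We have $\dg A=\sup\{n\mid\Ebb^n\ne0\}$, and $\db A$ is the projective dimension of $A$ in the corresponding exact category of bimodules.

\begin{definition}{\rm(\cite[Section~3.3]{GNP})}
Let $\vt\in\Ebb(Y',Y)$ be realized by $Y\to Z\to Y'$, and let $\lambda\in\Ebb^{n-1}(X,Y')$. A \emph{trivialization} of $(\vt,\lambda)$ is a preimage of $\lambda$ in $\Ebb^{n-1}(X,Z)$.
\end{definition}

It is shown there that the product $\vt\cup\lambda\in\Ebb^n(X,Y)$ is zero if and only if a trivialization exists. We need this in terms of cochains. A bounded derivation $D$ from $A$ to the bimodule of bounded operators $Y'\to Y$ makes $Y\oplus Y'$ into a module by $a(y,y')=(ay+D(a)y',ay')$. Let $\vt_D\in\Ebb(Y',Y)$ be the class of the resulting conflation.

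\begin{lemma}\label{LemTriv}
Let $\lambda\in\Ebb^{n-1}(X,Y')$ be represented by a cocycle $c$, and put
\[ (Dc)(a_1,\dots,a_n;x)=D(a_1)c(a_2,\dots,a_n;x). \]
Then $Dc$ represents $\vt_D\cup\lambda$ up to sign. The trivializations of $(\vt_D,\lambda)$ are the classes of the cochains $(-\phi,c)$ with $d\phi=Dc$.
\end{lemma}
\begin{proof}
We have $d(-\phi,c)=(Dc-d\phi,0)$. For $\phi=0$, this computes the connecting morphism $\vt_D\cup-$. Since cochains with values in $Y'$ lift to $Y\oplus Y'$, any preimage of $\lambda$ has a representative with second component $c$.
\end{proof}

\subsection{Almost commuting operators of finite rank}

\begin{definition}
Let $\Pcal$ be the set of contractions of finite rank on $H$. A \emph{basic set} is a subset of the form
\[ U(F,\eta)=\{p\in\Pcal\mid \|[p,a]\|<\eta\text{ for all }a\in F\}, \]
where $F\subseteq A$ is finite and $\eta>0$.
\end{definition}

A finite intersection of basic sets contains a basic set. The next lemma is the usual construction of quasicentral approximate units \cite{Arv}.

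\begin{lemma}\label{LemQC}
Let $H_0\subseteq H$ be a linear subspace whose closure reduces $\pi(A)$, and let $L\subseteq H_0$ be finite-dimensional. Every basic set contains a positive operator $p$ which has range in $H_0$ and is the identity on $L$. Such a $p$ dominates every positive contraction with range in $L$.
\end{lemma}
\begin{proof}
Let $P_M$ be the orthogonal projection onto $M$, where $M$ runs through the finite-dimensional spaces with $L\subseteq M\subseteq H_0$. This net converges strongly to a projection commuting with $\pi(A)$. So the bounded net of compact operators $[P_M,a]$ tends to $0$ in the weak operator topology, and hence weakly in the Banach space $K(H)$. Mazur's theorem, applied in a finite power of $K(H)$, gives a convex combination $p$ of the $P_M$ in the given basic set. It satisfies $P_L\le p\le1$.
\end{proof}

For $C^*$-algebras, these operators can be carried from one state to a nearby state.

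\begin{lemma}\label{LemMove}
Let $A$ be a $C^*$-algebra, $v$ a unit vector, and $L\subseteq\pi(A)v$ a finite-dimensional subspace containing $v$. Let $F=F^*\subseteq A$ be finite and $\eta>0$. Then $\omega_v$ has a weak$^*$ neighbourhood $W$ with the following property. For every unit vector $v'$ with $\omega_{v'}\in W$, there is a partial isometry $V$, isometric on $L$ and with range in $\pi(A)v'$, such that $\|Vv-v'\|<\eta$ and
\[ \|[Vp,a]\|\le\|[p,a]\|+\eta,\qquad \|[VpV^*,a]\|\le\|[p,a]\|+2\eta \]
for all $a\in F$ and all positive contractions $p$ with range in $L$.
\end{lemma}
\begin{proof}
Put $M=L+\sum_{a\in F}aL$ and choose an orthonormal basis $b_1v,\dots,b_rv$ of $M$ with $b_1=1$. Define $V_0\colon M\to H$ by $V_0(b_iv)=b_iv'$. As $\omega_{v'}\to\omega_v$, we have $V_0^*aV_0\to P_Ma|_M$ for every $a\in A$. So the isometry $V=V_0(V_0^*V_0)^{-1/2}$ is eventually defined, it satisfies $V^*aV\to P_Ma|_M$, and $\|Vv-v'\|\to0$. Extend $V$ by zero on $M^\perp$. For $\xi\in L$ and $a\in F$,
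\[ \|aV\xi-Va\xi\|^2=\langle V^*a^*aV\xi,\xi\rangle-2\operatorname{Re}\langle V^*aV\xi,a\xi\rangle+\|a\xi\|^2\longrightarrow0. \]
Thus $\|[V,a]P_L\|<\eta$ for all $a\in F$ if $W$ is small enough. The estimates follow from the Leibniz rule and the equality $p[V^*,a]=-([V,a^*]p)^*$.
\end{proof}

\subsection{Families of finitely additive measures}

We need a version of Rosenthal's lemma for filters. The proof adapts Kupka's argument \cite{Kup}.

\begin{lemma}\label{LemRos}
Let $\Gcal$ be a proper filter on a set $T$, and let $\Lambda>2^{|T|}$ be an infinite regular cardinal. Let $(m_\gamma)_{\gamma\in T\times\Lambda}$ be finitely additive complex measures on the power set of $T\times\Lambda$, with uniformly bounded variations. Assume that
\[ \lim_{t\to\Gcal}\ \sup_{\beta\in\Lambda}|m_{(t,\beta)}(E)|=0\quad\text{for every }E\subseteq T\times\Lambda. \]
Then $\inf_\gamma|m_\gamma(\{\gamma\})|=0$.
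\end{lemma}
\begin{proof}
Suppose that $|m_\gamma(\{\gamma\})|\ge2\ep>0$ for all $\gamma$. Call $E\subseteq T\times\Lambda$ \emph{large} if its image $T_E$ in $T$ belongs to $\Gcal$ and all its non-empty fibres have cardinality $\Lambda$. For large $E$, put
\[ s(E)=\sup_{\gamma\in E}|m_\gamma|(E\setminus\{\gamma\})\in[0,\infty). \]
It suffices to find a large $E'\subseteq E$ with $s(E')\le s(E)-\ep$, since iteration then gives a contradiction.

Partition $E$ into sets $E^\beta$ $(\beta\in\Lambda)$, each having exactly one point $\gamma(t,\beta)$ over every $t\in T_E$. By assumption, the set
\[ T^\beta=\{t\in T_E\mid |m_{\gamma(t,\beta)}(E^\beta)|\le\ep\} \]
belongs to $\Gcal$. Since $\Lambda>2^{|T|}$ is regular, there is $T'\in\Gcal$ such that $T^\beta=T'$ for $\Lambda$ many $\beta$. Divide these $\beta$ into disjoint sets $\Lambda_t$ $(t\in T')$ of cardinality $\Lambda$. The set $E'=\{\gamma(t,\beta)\mid t\in T',\ \beta\in\Lambda_t\}$ is large. For $\gamma=\gamma(t,\beta)\in E'$, we have $|m_\gamma|(E^\beta\setminus\{\gamma\})\ge\ep$ and $E'\cap E^\beta=\{\gamma\}$. Hence $|m_\gamma|(E'\setminus\{\gamma\})\le s(E)-\ep$.
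\end{proof}

\section{Commutator extensions}\label{S_Comm}

\subsection{Definition of commutator extensions}

Let $\Lambda$ be the successor of the cardinal $2^{|B(H)|}$, and put
\[ X=\ell^\infty(\Lambda,B(H)). \]
Pointwise left multiplication makes $X$ a module over $B(H)$, hence over $A$.

\begin{definition}
For $n\ge0$, let $Y_n$ be the image of the bounded map $A^{\pt(n+1)}\pt X\to\ell^\infty(\Pcal^n,X)$ which sends $b_0\otimes\dots\otimes b_n\otimes x$ to the function
\begin{equation}\label{EqElem}
\bp=(p_1,\dots,p_n)\longmapsto b_0[p_1,b_1]\cdots[p_n,b_n]x.
\end{equation}
With the quotient norm, $Y_n$ is a Banach left $A$-module, and $Y_0=X$. For $n\ge1$, $a\in A$ and $y\in Y_{n-1}$, put
\[ (D_n(a)y)(p_1,\dots,p_n)=[p_1,a]\,y(p_2,\dots,p_n). \]
\end{definition}

The equality $[p,a]b=[p,ab]-a[p,b]$ shows that $D_n(a)$ maps $Y_{n-1}$ to $Y_n$ with norm at most $2\|a\|$, and that $D_n$ is a derivation. We call $\vt_n=\vt_{D_n}\in\Ebb(Y_{n-1},Y_n)$ the $n$-th \emph{commutator extension}, and put
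\[ \Theta_n=\vt_n\cup\dots\cup\vt_1\in\Ebb^n(X,Y_n). \]
By Lemma~\ref{LemTriv}, we have $\Theta_n=0$ if and only if there is a bounded multilinear map $\phi\colon A^{n-1}\times X\to Y_n$ such that
\begin{equation}\label{EqPhi}
(d\phi)(a_1,\dots,a_n;x)(\bp)=[p_1,a_1]\cdots[p_n,a_n]x.
\end{equation}

\begin{definition}
A \emph{word} is a function $\Pcal^n\to B(H)$ of the form $\bp\mapsto B_0p_1B_1\cdots p_nB_n$, where $B_0,\dots,B_n$ are contractions. Let $\Wcal_n$ be the closed convex hull of the words, for pointwise convergence in the weak operator topology.
\end{definition}

\begin{lemma}\label{LemY}
Any $y\in Y_n$ has the following properties.
\begin{enumerate}
\item For each $\beta\in\Lambda$, the function $\bp\mapsto y(\bp)(\beta)$ belongs to $2^n\|y\|\Wcal_n$.
\item For each $\ep>0$, there is a basic set $U$ such that $\|y(\bp)\|\le\ep$ whenever some entry of $\bp$ lies in $U$.
\end{enumerate}
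\end{lemma}
\begin{proof}
For (1), expand the commutators in \eqref{EqElem}. Statement (2) is clear for finite sums of functions \eqref{EqElem}, and $y$ is a uniform limit of such sums.
\end{proof}

\begin{lemma}\label{LemW}
Any $w\in\Wcal_n$ has the following properties.
\begin{enumerate}
\item $\|w(\bp)\|\le1$ and $\|w(\bp)\|_1\le\min_i\rk p_i$.
\item Fix all entries of $\bp$ except two, and write $w(p,q)$ for the resulting function. If $0\le q_1\le q_1'\le\dots\le q_N\le q_N'$ in $\Pcal$, then for all unit vectors $\xi,\eta$,
\[ \sum_{t=1}^N\big|\langle(w(q_t,q_t')-w(q_t',q_t))\xi,\eta\rangle\big|\le2\sqrt N. \]
\item If $n=2$, then for all $p_i,q_i\in\Pcal$ and all unit vectors $\xi_i,\eta_i$ $(1\le i\le N)$,
\[ \Big|\sum_{i\ne j}\frac{\langle w(p_i,q_j)\xi_j,\eta_i\rangle}{i-j}\Big|\le4N. \]
\end{enumerate}
\end{lemma}
\begin{proof}
Each left-hand side is a lower semicontinuous seminorm in $w$, so we may assume that $w$ is a word. Then (1) is clear. In (2) and (3), we have $w(p,q)=B_0pB_1qB_2$ for fixed contractions $B_0,B_1,B_2$.

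(2) Put $e_t=q_t'-q_t$. We have
\[ w(q_t,q_t')-w(q_t',q_t)=B_0q_tB_1e_tB_2-B_0e_tB_1q_tB_2, \]
so the $t$-th summand is at most $\|e_tB_2\xi\|+\|e_tB_0^*\eta\|$. Since $\sum e_t^2\le\sum e_t\le1$, the Cauchy--Schwarz inequality gives the result.

(3) The numerator is $\langle B_1q_jB_2\xi_j,\,p_i^*B_0^*\eta_i\rangle$, an inner product of two vectors of norm at most one which depend only on $j$ and only on $i$, respectively. By Hilbert's inequality, the matrix with entries $1/(i-j)$ and zero diagonal has norm less than $4$.
\end{proof}

\subsection{Description of trivializations}

The size of $\Lambda$ is used only to obtain the uniformity in $z$ in part (3) below.

\begin{proposition}\label{PropPsi}
Let $n\ge2$ and suppose that $\Theta_n=0$. Then there are a constant $C$ and multilinear maps $\psi_\bp\colon A^{n-1}\times B(H)\to B(H)$, indexed by $\bp\in\Pcal^n$, with the following properties.
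\begin{enumerate}
\item $(d\psi_\bp)(a_1,\dots,a_n;z)=[p_1,a_1]\cdots[p_n,a_n]z$.
\item If $z$ and all entries of $\ba\in A^{n-1}$ have norm at most one, then the function $\bp\mapsto\psi_\bp(\ba;z)$ belongs to $C\Wcal_n$.
\item For any $\ba\in A^{n-1}$ and $\ep>0$, there is a basic set $U$ such that $\|\psi_\bp(\ba;z)\|\le\ep$ whenever $\|z\|\le1$ and some entry of $\bp$ lies in $U$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $\phi$ as in \eqref{EqPhi}, and an ultrafilter $\Ucal$ on $\Lambda$ all of whose members have cardinality $\Lambda$. Let $z1_\beta\in X$ be the function with value $z$ at $\beta$ and $0$ elsewhere. Put
\[ \psi_\bp(\ba;z)=\lim_{\beta\to\Ucal}\phi(\ba;z1_\beta)(\bp)(\beta), \]
where the limit is taken in the weak operator topology. Then (1) follows from \eqref{EqPhi}, and (2) follows from Lemma~\ref{LemY}~(1) with $C=2^n\|\phi\|$.

Suppose that (3) fails for $\ba$ and $\ep$. Let $T$ be the set of all $t=(\bp_t,z_t,\xi_t,\eta_t)$ such that $\bp_t\in\Pcal^n$, $\|z_t\|\le1$, $\|\xi_t\|=\|\eta_t\|=1$ and $|\langle\psi_{\bp_t}(\ba;z_t)\xi_t,\eta_t\rangle|>\ep$. Then $|T|\le|B(H)|$. For every basic set $U$, the set of $t\in T$ such that some entry of $\bp_t$ lies in $U$ is non-empty. These sets generate a proper filter $\Gcal$ on $T$.

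For each $t\in T$, the set
\[ \Lambda_t=\{\beta\in\Lambda\mid|\langle\phi(\ba;z_t1_\beta)(\bp_t)(\beta)\xi_t,\eta_t\rangle|>\ep\} \]
belongs to $\Ucal$, so it has cardinality $\Lambda$. A recursion of length $\Lambda$ gives an injection $\iota\colon T\times\Lambda\to\Lambda$ with $\iota(t,\beta)\in\Lambda_t$. For $E\subseteq T\times\Lambda$, let $x_E\in X$ have the value $z_t$ at $\iota(t,\beta)$ for each $(t,\beta)\in E$, and the value $0$ elsewhere. The formula
\[ m_{(t,\beta)}(E)=\langle\phi(\ba;x_E)(\bp_t)(\iota(t,\beta))\xi_t,\eta_t\rangle \]
defines finitely additive measures. They are uniformly bounded, and hence so are their variations. We have $\sup_\beta|m_{(t,\beta)}(E)|\le\|\phi(\ba;x_E)(\bp_t)\|$, which tends to $0$ along $\Gcal$ by Lemma~\ref{LemY}~(2). But $|m_\gamma(\{\gamma\})|>\ep$ for all $\gamma$, contrary to Lemma~\ref{LemRos}.
\end{proof}

\section{Non-vanishing of products}\label{S_Nonvan}

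\subsection{Spreading of vectors}

Let $S$ be the semigroup of all $a\in A$ such that $\|a\|\le1$ and $\pi(a)$ is unitary. Let $\Mcal$ be the set of finitely supported probability measures on $S$, with convolution $*$. For $\mu\in\Mcal$ and a unit vector $v$, put
\[ \Delta(\mu)=\sum_a\mu(a)\,a\otimes\pi(a)^*\in A\pt B(H),\qquad
\rho(\mu,v)=\sum_a\mu(a)\,\pi(a)^*P_v\pi(a), \]
where $P_v$ is the orthogonal projection onto $\mathbb{C}v$. The operator $\rho(\mu,v)$ is positive of trace one. Its norm is small when $\mu$ spreads $v$ over many directions.

\begin{remark}\label{RemRho}
We record three direct consequences of the definitions.
\begin{enumerate}
\item $\Delta(\nu*\mu)$ is the image of $\Delta(\mu)$ under the contraction $x\otimes y\mapsto\sum_a\nu(a)\,ax\otimes y\pi(a)^*$.
\item $\|\rho(\mu,v)-\rho(\mu',v)\|\le\|\Delta(\mu)-\Delta(\mu')\|$. Also $\|\rho(\nu*\mu,v)\|\le\|\rho(\nu,v)\|$, because $\rho(\nu*\mu,v)$ is an average of unitary conjugates of $\rho(\nu,v)$.
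\item If $A$ is a $C^*$-algebra, then $S$ is its unitary group, and $\|\rho(\mu,v)\|$ is the norm of the Gram matrix $\big(\sqrt{\mu(a)\mu(b)}\,\omega_v(ab^*)\big)_{a,b}$. So it is a weak$^*$ continuous function of $\omega_v$, and can be computed from a vector inducing this state in any $*$-representation.
\end{enumerate}
\end{remark}

\begin{condition}\label{Cond}
We say that $(A,\pi)$ satisfies (Sp) if the following holds. Let $m\ge1$ and $\ep>0$, and let $\Phi$ assign a basic set to each finite subset of $S$. Then there are a unit vector $v$, operators $0\le p_1\le\dots\le p_m$ in $\Pcal$, and measures $\mu_1,\dots,\mu_m\in\Mcal$ such that, for all $j$,
\begin{itemize}
\item[(i)] $\|p_jv-v\|<\ep$,
\item[(ii)] $p_j\in\Phi\big(\bigcup_{i<j}\operatorname{supp}\mu_i\big)$,
\item[(iii)] $\|\Delta(\mu_i*\mu_j)-\Delta(\mu_j)\|<\ep$ for $i<j$,
\item[(iv)] $\rk(p_j)\,\|\rho(\mu_j,v)\|<\ep$.
\end{itemize}
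\end{condition}

\begin{proposition}\label{PropHaar}
Suppose that $f\in S$ and a unit vector $v$ satisfy $\langle\pi(f)^kv,v\rangle=0$ for all $k\ge1$. Then {\rm(Sp)} holds.
\end{proposition}
\begin{proof}
Let $\nu_N$ be the uniform measure on $\{1,f,\dots,f^{N-1}\}$. The vectors $\pi(f)^{-k}v$ are orthonormal, so $\|\rho(\nu_N,v)\|=1/N$. Moreover $\|\Delta(\nu_M*\nu_N)-\Delta(\nu_N)\|\le2M/N$. We choose $p_1,\mu_1,p_2,\mu_2,\dots$ in this order. Lemma~\ref{LemQC} with $H_0=H$ gives $p_j$ which satisfies (ii) and is the identity on $v$ and on the ranges of its predecessors. Then $\mu_j=\nu_N$ satisfies (iii) and (iv) for large $N$.
\end{proof}

\subsection{Products of arbitrary length}

\begin{theorem}\label{ThmAll}
If $(A,\pi)$ satisfies {\rm(Sp)}, then $\Theta_n\ne0$ for every $n\ge1$. In particular, $X$ has infinite projective dimension and $\dg A=\db A=\infty$.
\end{theorem}
\begin{proof}
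Since $\Theta_{n+1}=\vt_{n+1}\cup\Theta_n$, we may assume $n\ge2$. Suppose that $\Theta_n=0$, and take $\psi$ and $C$ from Proposition~\ref{PropPsi}.

\medskip\noindent\underline{Choice of the data.}
Put $C'=n!\,C$ and fix an integer $N>(2nC')^2$. By Ramsey's theorem, there is $m$ such that every colouring of the $2n$-element subsets of $\{1,\dots,m-1\}$ with $n-1$ colours has a homogeneous set of size $2n-3+3N$. Choose $\ep>0$ with
\begin{equation}\label{EqEps}
nC'\ep+n!\,\ep+n!\,2^n\ep+n(n\ep+\sqrt{n\ep})\le\tfrac12.
\end{equation}
For each finite $F\subseteq S$, choose a basic set $\Phi(F)\subseteq U(F,\ep)$ which satisfies Proposition~\ref{PropPsi}~(3) for $\ep$ and for all $\ba\in F^{n-1}$. Let $v$, $p_j$, $\mu_j$ be given by (Sp).

Consider any indices
\begin{equation}\label{EqTuple}
1\le c_1<k_1<c_2<k_2<\dots<c_n<k_n<m,
\end{equation}
and put $k_{n+1}=m$. Define
\[ \Psi_\bc=\sum_{\sigma\in\mathfrak S_n}\sgn(\sigma)\,\psi_{(p_{c_{\sigma(1)}},\dots,p_{c_{\sigma(n)}})}. \]
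For indices $l_1,\dots,l_n$, put
\[ R_\bc(l_1,\dots,l_n)=\Av\ \Psi_\bc(b_1,\dots,b_{n-1};\pi(b_n))\,\pi(b_1\cdots b_n)^*, \]
where the $b_j\in S$ are independent with laws $\mu_{l_j}$. For $1\le i\le n-1$, put
\[ r_i=\langle R_\bc(k_1,\dots,k_{i-1},k_{i+1},\dots,k_{n+1})v,v\rangle. \]
We first show that $|r_i|\ge1/(2n)$ for some $i$.

Let $a_1,\dots,a_{n+1}\in S$ be independent with laws $\mu_{k_1},\dots,\mu_{k_{n+1}}$, and put $g_i=\pi(a_1\cdots a_i)$, $g_0=1$. Proposition~\ref{PropPsi}~(1) gives
\begin{equation}\label{EqKey}
\begin{split}
&\Av\big\langle(d\Psi_\bc)(a_1,\dots,a_n;\pi(a_{n+1}))\,g_{n+1}^*v,v\big\rangle\\
&\qquad=\sum_\sigma\sgn(\sigma)\Av\big\langle[p_{c_{\sigma(1)}},a_1]\cdots[p_{c_{\sigma(n)}},a_n]\,g_n^*v,v\big\rangle.
\end{split}
\end{equation}

\medskip\noindent\underline{The right-hand side.}
If $\sigma\ne\mathrm{id}$, then $\sigma(i)>i$ for some $i$. In this case $c_{\sigma(i)}>k_i$, so $\|[p_{c_{\sigma(i)}},a_i]\|\le\ep$ by (ii). These terms contribute at most $n!\,2^n\ep$ in total. For $\sigma=\mathrm{id}$, we have
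\[ [p_{c_1},a_1]\cdots[p_{c_n},a_n]g_n^*=Q_1\cdots Q_n,\qquad Q_i=g_{i-1}p_{c_i}g_{i-1}^*-g_ip_{c_i}g_i^*. \]
Each $Q_i$ is a contraction, being a difference of positive contractions. By (i) and (ii),
\[ \|Q_iv-v\|\le i\ep+\|p_{c_i}g_i^*v\|. \]
By (iii) and Remark~\ref{RemRho}~(1), the tensor $\Delta(\mu_{k_1}*\dots*\mu_{k_i})$ is within $(i-1)\ep$ of $\Delta(\mu_{k_i})$. Since $\rk p_{c_i}\le\rk p_{k_i}$, condition (iv) gives
\[ \Av\|p_{c_i}g_i^*v\|^2\le\Av\langle g_ip_{c_i}g_i^*v,v\rangle\le\Tr\big(p_{c_i}\rho(\mu_{k_i},v)\big)+(i-1)\ep\le i\ep. \]
Therefore $\Av\|Q_1\cdots Q_nv-v\|\le\sum_i\Av\|Q_iv-v\|\le n(n\ep+\sqrt{n\ep})$.

\medskip\noindent\underline{The left-hand side.}
Expand $d\Psi_\bc$ by \eqref{EqDiff}. The first term is
\[ \Tr\big(R_\bc(k_2,\dots,k_{n+1})\,\rho(\mu_{k_1},v)\big). \]
By Lemma~\ref{LemW}~(1), the first factor has trace norm at most $C'\rk p_{c_1}$. So this term has modulus at most $C'\ep$ by (iv).

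For $1\le i\le n-1$, the term containing $b=a_ia_{i+1}$ depends on $a_i,a_{i+1}$ only through a bilinear form in $(b,\pi(b)^*)$ of norm at most $C'$. By (iii), replacing the law of $b$ by $\mu_{k_{i+1}}$ changes it by at most $C'\ep$. After this replacement, it is equal to $(-1)^ir_i$.

The last term contains $\Psi_\bc(a_1,\dots,a_{n-1};\pi(a_na_{n+1}))$. Every tuple occurring in $\Psi_\bc$ has $p_{c_n}$ as an entry, and $c_n>k_{n-1}$. By (ii) and the choice of $\Phi$, this term has modulus at most $n!\,\ep$.

Now \eqref{EqEps} and \eqref{EqKey} give $\big|\sum_{i=1}^{n-1}(-1)^ir_i-1\big|\le1/2$. Hence $|r_i|\ge1/(2n)$ for some $i$.

\medskip\noindent\underline{Application of Ramsey's theorem.}
Colour each set \eqref{EqTuple} by such an $i$, and take a homogeneous set of size $2n-3+3N$, with colour $i$. Use its first $2i-2$ elements as $c_1,\dots,k_{i-1}$, and its last $2n-2i-1$ elements as $k_{i+1},\dots,k_n$. Divide the other $3N$ elements into $N$ consecutive triples. Each triple can serve as $(c_i,k_i,c_{i+1})$, and we obtain $N$ values $r_i^{(1)},\dots,r_i^{(N)}$ of $r_i$, all of modulus at least $1/(2n)$.

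The definition of $r_i$ does not involve $k_i$. So the laws of $b_1,\dots,b_n$ are the same for all $N$ triples, and only the pair $(p_{c_i},p_{c_{i+1}})$ varies. These pairs form an increasing chain as in Lemma~\ref{LemW}~(2). Group the summands of $\Psi_\bc$ into $n!/2$ differences by exchanging $p_{c_i}$ and $p_{c_{i+1}}$. For fixed $b_1,\dots,b_n$, apply Lemma~\ref{LemW}~(2) to each difference, with $\xi=\pi(b_1\cdots b_n)^*v$ and $\eta=v$. Averaging, we obtain
\[ \frac N{2n}\le\sum_{t=1}^N|r_i^{(t)}|\le C'\sqrt N. \]
This contradicts the choice of $N$.
\end{proof}

\begin{example}
Let $A=C[0,1]$, let $f(t)=\exp(2\pi\sqrt{-1}\,t)$, and let $v$ induce integration against Lebesgue measure. Proposition~\ref{PropHaar} and Theorem~\ref{ThmAll} give $\dg C[0,1]=\infty$.
\end{example}

\subsection{Products of length two}

For $C^*$-algebras, the second product is non-zero even when (Sp) fails. The last step of the proof is the unboundedness of triangular truncation, a classical tool for estimates of this kind (compare \cite{H2}).

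\begin{theorem}\label{ThmTwo}
If $A$ is an infinite-dimensional $C^*$-algebra, then $\Theta_2\ne0$.
\end{theorem}
\begin{proof}
Suppose that $\Theta_2=0$, and take $\psi$ and $C$ from Proposition~\ref{PropPsi}. Since $A$ has a self-adjoint element with infinite spectrum, it contains pairwise orthogonal positive elements $z_1,z_2,\dots$ of norm one. Choose unit vectors $v_i$ with $z_iv_i=v_i$, and let $\omega_v$ be a weak$^*$ cluster point of $(\omega_{v_i})$. We have $z_kv_i=0$ for $k\ne i$, and hence $z_kv=0$ for all $k$.

Put $\ep=1/8$, and let $U_i$ be the basic set given by Proposition~\ref{PropPsi}~(3) for $z_i$ and $\ep$. After passing to a subsequence, there are $T_j\in\Pcal$ such that
\[ \|T_j^*v_j-v\|\le\ep,\qquad T_j,T_j^*\in U_i\quad(i<j). \]
Indeed, at the $j$-th step take $F=F^*$ and $\eta\le\ep$ with $U(F,2\eta)\subseteq\bigcap_{i<j}U_i$. Lemma~\ref{LemQC} gives a positive $p\in U(F,\eta)$ with $pv=v$ and range $L\subseteq\pi(A)v$. Choose as $v_j$ a later term of the sequence whose state lies in the neighbourhood $W$ of Lemma~\ref{LemMove}, and put $T_j=Vp$.

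For $i\ne j$, put
\[ M_{ij}=\langle\psi_{(T_i,T_j^*)}(z_i;\pi(z_j))v_j,v_i\rangle,\qquad M'_{ij}=\langle\psi_{(T_i,T_j^*)}(z_j;1)v_j,v_i\rangle. \]
Since $z_iz_j=0$, Proposition~\ref{PropPsi}~(1) evaluated at $(z_i,z_j;1)$ gives
\[ M'_{ij}+M_{ij}=\langle[T_i,z_i][T_j^*,z_j]v_j,v_i\rangle=-\langle(1-z_j)T_j^*v_j,(1-z_i)T_i^*v_i\rangle. \]
The last expression is within $2\ep$ of $-1$. If $i<j$, then $|M_{ij}|\le\ep$. If $i>j$, then $|M'_{ij}|\le\ep$, so $|M_{ij}+1|\le3\ep$. Hence, with indices in $\{1,\dots,N\}$,
\begin{equation}\label{EqHilb}
\Big|\sum_{i\ne j}\frac{M_{ij}}{i-j}\Big|\ge\frac12\sum_{i>j}\frac1{i-j}.
\end{equation}
On the other hand, let $s_k,t_k$ $(1\le k\le N)$ be independent uniform signs. The elements $a=\sum s_kz_k$ and $b=\sum t_kz_k$ have norm one, and
\[ M_{ij}=\Av\langle\psi_{(T_i,T_j^*)}(a;\pi(b))\,t_jv_j,\,s_iv_i\rangle. \]
By Lemma~\ref{LemW}~(3), the left-hand side of \eqref{EqHilb} is at most $4CN$. The right-hand side has order $N\log N$, a contradiction.
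\end{proof}

\section{Homological dimensions of $C^*$-algebras}\label{S_Cstar}

\begin{definition}
A \emph{matricial series} of a $C^*$-algebra $A$ is a finite chain of closed ideals $0=I_0\subseteq\dots\subseteq I_r=A$ such that each $I_{j+1}/I_j$ is a $c_0$-sum of finite-dimensional full matrix algebras.
\end{definition}

This section is devoted to our main result.

\begin{theorem}\label{ThmMain}
Let $A$ be an infinite-dimensional $C^*$-algebra, not necessarily unital.
\begin{enumerate}
\item We have $\dg A\ge2$.
\item If $A$ has no matricial series, then $\dg A=\db A=\infty$.
\item If $A$ is separable and has a matricial series, then $\dg A=\db A=2$.
\end{enumerate}
\end{theorem}

Both dimensions are $0$ for finite-dimensional $C^*$-algebras, so this covers all separable ones. A closed ideal of a $c_0$-sum of matrix algebras is again such a sum. Hence $A$ has a matricial series if and only if its unitization has one, and we may continue to assume that $A$ is unital.

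\subsection{Algebras without a matricial series}

For a $C^*$-algebra $B$, let $J(B)$ be the closed span of its finite-dimensional ideals. It is the $c_0$-sum of the minimal ones, which are matrix algebras. Define ideals of $A$ by $J_0=0$ and $J_{k+1}/J_k=J(A/J_k)$. If $A$ has no matricial series, then $J_m\ne A$ for all $m$.

We use two known results.
\begin{itemize}
\item[(a)] If a pure state vanishes on the intersection of the kernels of a family of irreducible representations, then it is a weak$^*$ limit of vector states of members of this family \cite[3.4.1]{Di}.
\item[(b)] If every self-adjoint element of $A$ has countable spectrum, that is, if $A$ is \emph{scattered}, then every finite subset of $A$ can be approximated arbitrarily well by elements of a finite-dimensional $C^*$-subalgebra (see \cite{GK,Kus}).
\end{itemize}

\begin{lemma}\label{LemSpread}
Let $\omega$ be a state vanishing on $J_{k+1}$, let $W$ be a weak$^*$ neighbourhood of $\omega$, and let $\delta>0$. Then there are a state $\omega_{v'}\in W$ vanishing on $J_k$ and a measure $\nu\in\Mcal$ such that $\|\rho(\nu,v')\|<\delta$.
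\end{lemma}
\begin{proof}
Put $B=A/J_k$, and assume that $W$ is open. By the Krein--Milman theorem, $W$ contains an average $\frac1N\sum_{i=1}^N\omega_i$ of pure states of $B$ vanishing on $J(B)$. Repeating terms, we may assume that $1/N<\delta$.

Let $\Sigma$ be a finite set of classes of finite-dimensional irreducible representations of $B$. The intersection of the kernels of all other irreducible representations embeds into $\bigoplus_{\sigma\in\Sigma}\sigma(B)$, so it is contained in $J(B)$. By (a), each $\omega_i$ is a limit of pure states of $B$ whose representations are not in $\Sigma$. We may therefore perturb the $\omega_i$ one at a time among the pure states of $B$, keeping their average in $W$, so that those with finite-dimensional representations are pairwise inequivalent.

Let $(H_i,v_i)$ be the corresponding GNS representations. The average state is induced by $w=N^{-1/2}(v_1,\dots,v_N)\in\bigoplus H_i$. In the Hilbert space of Hilbert--Schmidt operators on $\bigoplus H_i$, consider the closure of the convex set $\{\rho(\nu,w)\mid\nu\in\Mcal\}$. It is invariant under conjugation by the unitaries of $A$, so its unique element $R$ of minimal norm commutes with $A$. The blocks of $R$ are compact intertwiners between irreducible representations, so the off-diagonal blocks vanish. The diagonal blocks have norm at most $1/N$, as is the case for every $\rho(\nu,w)$. Thus $\|R\|<\delta$, and $\|\rho(\nu,w)\|<\delta$ for some $\nu$. We conclude by Remark~\ref{RemRho}~(3).
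\end{proof}

\begin{lemma}\label{LemInv}
Assume that $A$ is scattered. For any $\nu_1,\dots,\nu_s\in\Mcal$ and $\delta>0$, there is $\mu\in\Mcal$ such that $\|\Delta(\nu_i*\mu)-\Delta(\mu)\|<\delta$ for all $i$.
\end{lemma}
\begin{proof}
By (b), there is a finite-dimensional $C^*$-subalgebra $B\ni1$ at distance less than $\delta/2$ from each point of the supports of the $\nu_i$. It is spanned by a finite group $G$ of unitaries, for instance the product of the groups of signed permutation matrices in its simple factors. Let $\mu$ be uniform on $G$. For the outer actions on $A\pt B(H)$, the equality $b\Delta(\mu)=\Delta(\mu)b$ holds for $b\in G$, hence for $b\in B$. Consequently $\|u\Delta(\mu)u^*-\Delta(\mu)\|\le2\operatorname{dist}(u,B)$ for every unitary $u$. Now use Remark~\ref{RemRho}~(1).
\end{proof}

\begin{proposition}\label{PropSp}
If $A$ is not scattered, or if $A$ has no matricial series, then {\rm(Sp)} holds.
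\end{proposition}
\begin{proof}
Suppose that a self-adjoint element has uncountable spectrum. This spectrum maps continuously onto the unit circle $\mathbb T$, so $A$ contains a unitary $f$ with spectrum $\mathbb T$. Extend Haar measure from $C^*(f)$ to a state of $A$, and apply Proposition~\ref{PropHaar}.

Now let $A$ be scattered without a matricial series, and fix $m,\ep,\Phi$. By induction on $j=0,\dots,m$, we construct a unit vector $v$, operators $0\le p_1\le\dots\le p_j$ in $\Pcal$ and measures $\mu_1,\dots,\mu_j$ such that
\begin{itemize}
\item conditions (i)--(iv) hold for all indices up to $j$,
\item $\omega_v$ vanishes on $J_{m-j}$, and the ranges of the $p_i$ lie in $\pi(A)v$.
\end{itemize}
The vector and the operators are modified at each step, while the measures are kept. For $j=0$, take any state vanishing on $J_m\ne A$.

Assume that the data are given for some $j<m$. Lemma~\ref{LemQC} with $H_0=\pi(A)v$ gives an operator $p_{j+1}$ which satisfies (ii), fixes $v$ and dominates its predecessors. Let $L$ be its range and $r=\dim L$. The conditions (i), (ii) for indices up to $j+1$, and (iv) for indices up to $j$, are finitely many strict inequalities. By Lemma~\ref{LemMove} and Remark~\ref{RemRho}~(3), there is a neighbourhood $W$ of $\omega_v$ such that they remain true when $v$ is replaced by any unit vector $v'$ with $\omega_{v'}\in W$, and each $p_i$ by $Vp_iV^*$. Here we use
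\[ \|Vp_iV^*v'-v'\|\le\|p_iv-v\|+\|Vv-v'\|. \]
This replacement preserves the ranks and the order, and the new ranges lie in $\pi(A)v'$.

By Lemma~\ref{LemSpread}, we can choose such a $v'$ with $\omega_{v'}(J_{m-j-1})=0$, together with $\nu\in\Mcal$ satisfying $\|\rho(\nu,v')\|<\ep/(2r)$. Apply Lemma~\ref{LemInv} to $\nu,\mu_1,\dots,\mu_j$ and $\delta=\ep/(2r)$, and call the resulting measure $\mu_{j+1}$. It satisfies (iii). By Remark~\ref{RemRho}~(2),
\[ \|\rho(\mu_{j+1},v')\|\le\|\rho(\nu*\mu_{j+1},v')\|+\frac\ep{2r}<\frac\ep r, \]
so (iv) also holds. This completes the induction.
\end{proof}

\subsection{Separable algebras with a matricial series}

\begin{proposition}\label{PropUpper}
If $A$ is separable and has a matricial series $(I_j)$, then $\db A\le2$.
\end{proposition}
\begin{proof}
The class of AF algebras is closed under extensions, ideals and quotients \cite[Chapter~III]{Da}. So all $I_j$ and $A/I_j$ are AF. A surjection of $C^*$-algebras onto a separable nuclear one has a bounded linear section \cite{CE}. Hence $I_j\to A\to A/I_j$ and $I_j\to I_{j+1}\to I_{j+1}/I_j$ are conflations of bimodules. By the long exact sequence, it suffices to show that each bimodule $I_{j+1}/I_j$ has projective dimension at most $2$. Put $I=I_j$, $B=A/I$ and $E=I_{j+1}/I$.

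Choose orthogonal projections $q_i\in I$ whose partial sums form an approximate unit of $I$. For $x\in I$ and a finite set $F$ of indices, the tensor $\sum_{i\in F}xq_i\otimes q_i$ is the average of $x(\sum_Fs_iq_i)\otimes(\sum_Fs_iq_i)$ over all signs $s_i$. So its norm is at most $\|x\sum_Fq_i\|$. It follows that $x\mapsto\sum_ixq_i\otimes q_i$ is a bounded left module section of $A\pt I\to I$. Thus $I$ is projective as a left module, and likewise as a right module.

Tensoring the left and right resolutions $I\to A$ of $B$, with the Banach space $E$ in the middle, gives a resolution
\[ 0\to I\pt E\pt I\to(A\pt E\pt I)\oplus(I\pt E\pt A)\to A\pt E\pt A\to B\pt E\pt B\to0 \]
by projective bimodules, which splits as a complex of Banach spaces.

It remains to see that $E$ is a retract of $B\pt E\pt B$. Write $E$ as the $c_0$-sum of matrix algebras $E_i$, with unitary groups $G_i$. For a finitely supported $x=(x_i)$, put
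\[ \kappa(x)=\sum_i\int_{G_i}x_ig\otimes g^*\,dg. \]
This is also the integral of $xg\otimes g^*$ over the product of the $G_i$ with $x_i\ne0$, so $\|\kappa(x)\|\le\|x\|$. By invariance of Haar measure, $\kappa$ extends to a bimodule section $E\to E\pt E$ of the multiplication. Then $(\kappa\otimes\mathrm{id})\kappa$ gives a bimodule section of the multiplication $B\pt E\pt B\to E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
Part (1) follows from Theorem~\ref{ThmTwo}. Part (2) follows from Proposition~\ref{PropSp} and Theorem~\ref{ThmAll}. Part (3) follows from (1), Proposition~\ref{PropUpper} and the inequality $\dg A\le\db A$.
\end{proof}

\begin{example}\label{ExList}
\begin{enumerate}
\item Let $K$ be a compact Hausdorff space. A matricial series of $C(K)$ corresponds to a finite filtration of $K$ by closed sets with discrete differences. It exists if and only if the derived set $K^{(m)}$ is empty for some finite $m$. In all other cases $\dg C(K)=\infty$. This includes countable spaces, such as the ordinal interval $[0,\omega^\omega]$.
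\item A simple $C^*$-algebra with a matricial series is a matrix algebra. So every infinite-dimensional simple $C^*$-algebra has infinite global dimension. Examples are $K(\ell^2)$, the CAR algebra and the Cuntz algebras.
\item An infinite-dimensional von Neumann algebra contains $\ell^\infty$, so it is not scattered. By Proposition~\ref{PropSp} and Theorem~\ref{ThmAll}, its global dimension is infinite. In particular $\dg\ell^\infty=\dg B(\ell^2)=\infty$.
\end{enumerate}
\end{example}

\section{Homological dimensions of uniform algebras}\label{S_Unif}

A \emph{uniform algebra} on a compact Hausdorff space $K$ is a closed unital subalgebra of $C(K)$ which separates points. We use a theorem of Pe{\l}czy\'nski \cite{P}: if $B$ is a uniform algebra on an uncountable compact metric space, then there is an uncountable closed subset $Z$ such that every function in $C(Z)$ has an extension in $B$ of the same norm.

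\begin{theorem}\label{ThmUnif}
Let $A$ be a uniform algebra on $K$. If $\dg A<\infty$, then $A=C(K)$ and $K^{(m)}=\emptyset$ for some finite $m$. The converse holds if $K$ is metrizable.
\end{theorem}
\begin{proof}
Suppose that some $h\in A$ has uncountable range. The closed unital subalgebra generated by $h$ is a uniform algebra on $h(K)$. The set $Z$ in Pe{\l}czy\'nski's theorem maps continuously onto $\mathbb T$, so there is $f\in A$ with $\|f\|=1$ and $\mathbb T\subseteq f(K)$. Choose a Radon probability measure $\nu$ on $f^{-1}(\mathbb T)$ whose image under $f$ is Haar measure. Let $A$ act on $H=L^2(\nu)$ by multiplication. Proposition~\ref{PropHaar} applies to $f$ and $v=1$, and Theorem~\ref{ThmAll} gives $\dg A=\infty$.

Hence, if $\dg A<\infty$, then $h(K)$ is countable for every $h\in A$. Such a compact set has empty interior and connected complement in $\mathbb C$, so $\bar h\in A$ by Lavrentiev's theorem. The Stone--Weierstrass theorem gives $A=C(K)$. The remaining assertions follow from Theorem~\ref{ThmMain} and Example~\ref{ExList}~(1).
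\end{proof}

\begin{corollary}
The disc algebra, the ball and polydisc algebras, and the algebra $H^\infty$ of bounded holomorphic functions on the disc have infinite global dimension and infinite bidimension.
\end{corollary}
\begin{proof}
Each of them is a uniform algebra on its spectrum, and none is closed under complex conjugation.
\end{proof}

\end{document}
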